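\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title{Maximal chains and automorphisms of the Calkin algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\sbst}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\rs}{\mathord{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Proj}{\mathrm{Proj}}
\newcommand{\Fn}{\operatorname{Fn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
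\newtheorem{rem}[theorem]{Remark}
\newtheorem{Qn}[theorem]{Question}

\begin{document}

\begin{abstract}
Hadwin proved that the Continuum Hypothesis makes all maximal chains of
projections in the Calkin algebra order-isomorphic, and conjectured the
converse. Wofsey showed that non-isomorphic maximal chains can exist.
We refute Hadwin's conjecture by carrying an argument of Tsaban and Shelah
from towers of sets to chains of projections. Our models are Cohen
extensions, and their continuum can be arbitrarily large.
We then show that adding more than continuum many Cohen reals to any model
makes every automorphism of the Calkin algebra inner. Thus all of its
automorphisms may be inner while $P(\w)/\Fin$ has nontrivial ones.
\end{abstract}

\maketitle

\section{Introduction}

The projections of the Calkin algebra are a noncommutative counterpart of
$P(\w)/\Fin$, and their chains have been studied from this point of view in
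\cite{HAD}, \cite{WEA}, \cite{WOF}, and \cite{FW}.
In the commutative setting, Tsaban \cite{TS} treated chains by topological
means. He observed that a tower cannot be split into countably many pieces
with pseudo-intersections \cite[Lemma 2.7]{TS}. Applying this to the images of
basic open sets leads to Shelah's theorem that no continuous image of $2^\w$
is a tower \cite[Theorem 2.10]{TS}.
Here we adapt this argument to the Calkin algebra, and use it to settle a
conjecture of Hadwin.

\subsection{Preliminaries}
Let $H=\ell_2(\w)$, with standard basis $(e_n)$. Let $\B$ be the algebra of
bounded operators on $H$, and $\K$ the ideal of compact operators. The
\emph{Calkin algebra} is $\C=\B/\K$, and $\pi:\B\to\C$ is the quotient map.
The set $\cP$ of projections in $\C$ is ordered by $q\le p$ iff $(1-p)q=0$.
The map $p\mapsto 1-p$ reverses this order. A \emph{chain} is a linearly
ordered subset of $\cP$. \emph{Automorphism} means $*$-automorphism.

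The closed unit ball $\B_1$ of $\B$ is given the strong$^*$ topology. It is a
Polish space on which multiplication and the adjoint are continuous. The set
$\Proj$ of projections in $\B$ and the unitary group $\cU$ are closed
subspaces. The map $\pi$ sends $\B_1$ onto the unit ball of $\C$, and $\Proj$
onto $\cP$. If $R_n$ is the projection onto $\ell_2(\w\sm n)$, then
$$\|\pi(a)\|=\inf_n\|aR_n\|.$$
Since the norm is lower semicontinuous in the strong topology, conditions such
as $ab-ba\in\K$ or $\pi(a)\le\pi(b)$ are Borel.

\subsubsection*{The Main Problem}
We write $\fc=2^{\aleph_0}$, and $CH$ for $\fc=\aleph_1$.

\begin{theorem}[Hadwin \cite{HAD}]
Under $CH$, any two maximal chains in $\cP$ are order-isomorphic.
\end{theorem}

Hadwin conjectured a positive answer to the following.

\begin{prob}[\cite{HAD}]\label{hadwin}
If all maximal chains in $\cP$ are order-isomorphic, does $CH$ follow?
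\end{prob}

Wofsey \cite[Corollary 1.6]{WOF} forced the existence of two non-isomorphic
maximal chains, and left the conjecture open. Weaver \cite{WEA} considered it
unlikely. Farah and Wofsey \cite{FW} noted that its analogue for $P(\w)/\Fin$
fails after adding $\aleph_2$ Cohen reals to a model of $CH$, by the method of
Shelah and Stepr\=ans \cite{SS}, and that this proof does not transfer directly
to $\cP$. We answer Problem \ref{hadwin} in the negative.

\begin{theorem}\label{chains}
Assume one of the following.
\begin{enumerate}
\item $CH$ holds and $\kappa=\aleph_2$.
\item The axiom of constructibility holds, and $\kappa\ge\aleph_2$ is a
cardinal of uncountable cofinality.
\end{enumerate}
After adding $\kappa$ Cohen reals, $\fc=\kappa$ and all maximal chains in $\cP$
are order-isomorphic.
\end{theorem}

The proof uses Baire category to describe the position of a new operator
relative to the old ones. With commutation in place of order, the same plan
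applies to a second problem.

Brown, Douglas, and Fillmore \cite{BDF} asked whether $\C$ has outer
automorphisms. It does under $CH$ (Phillips and Weaver \cite{PW}), and even if
$\fd=\aleph_1$ and $2^{\aleph_0}<2^{\aleph_1}$ (Farah and Geschke, see
\cite[\S1]{FA}). In the other direction we have the following.

\begin{theorem}[Farah {\cite[Theorem 1]{FA}}]\label{farah}
Todor\v{c}evi\'c's Open Coloring Axiom $OCA$ implies that all automorphisms of
$\C$ are inner.
\end{theorem}

$OCA$ also implies that all automorphisms of $P(\w)/\Fin$ are trivial, that is,
induced by bijections between cofinite sets \cite{DFV}. Farah and Shelah
\cite{FS} showed that $\C$ can have outer automorphisms while $P(\w)/\Fin$ has
only trivial ones. As far as we know, the reverse situation was not known to be
consistent. It is a consequence of our second result (see Corollary
\ref{consistent}).

\begin{theorem}\label{inner}
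Let $\kappa>\fc$ be a cardinal. After adding $\kappa$ Cohen reals, all
automorphisms of $\C$ are inner.
\end{theorem}

For other recent work on these models, see Koszmider \cite{KO} on maximal
abelian subalgebras of $\C$, and Brian and Dow \cite{BD} on automorphisms of
$P(\w)/\Fin$.

\subsection{Cohen reals}
The material in this subsection is standard. Let $\kappa>\fc$ in the ground
model $V$, and let $G$ be $\Fn(\kappa,2)$-generic over $V$. For $I\sbst\kappa$
in $V$, put $V_I=V[G\cap\Fn(I,2)]$.

An operator is coded by its matrix, and hence by a real. Subsets of $\C$ are
handled through their sets of representatives. For an inner model $W$, we
identify $\C^W$ with the set of cosets having a representative in $W$. This
respects the algebraic operations and the norm.

Assume that $|I|<\kappa$, and let $W=V_I$. For $s\in 2^{<\w}$, let $[s]$ be the
set of extensions of $s$ in $2^\w$.
\begin{itemize}
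\item[(C1)] Let $Y$ be $\B_1$ or $\Proj$. Every point of $Y$ in $V[G]$ is of the
form $f(c)$, where $c\in 2^\w$ is Cohen over $W$, and $f:2^\w\to Y$ is a Borel
function coded in $W$.
\item[(C2)] Let $E\sbst 2^\w$ be a Borel set coded in $W$. A condition
$s\in 2^{<\w}$ forces over $W$ that the Cohen real is in $E$ iff $E$ is
comeager in $[s]$.
\end{itemize}

Let $\dot R$ be a name for a set of reals $R$, and let $\theta$ be a
sufficiently large regular cardinal. In $V$, say that $M\prec H(\theta)$ is
\emph{suitable} for $\dot R$ if $\kappa,\dot R\in M$, $|M|<\kappa$, and $M$ is
countably closed (i.e., $[M]^\w\sbst M$). Suitable models exist because
$\kappa>\fc$.

\begin{lem}\label{reflect}
Let $M$ be suitable for $\dot R$, and $W=V_{M\cap\kappa}$.
\begin{enumerate}
\item $R\cap W\in W$.
\item A statement of second order arithmetic, with one additional predicate and
with parameters from $W$, holds of $R$ in $V[G]$ iff it holds of $R\cap W$
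in $W$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I=M\cap\kappa$. By the countable chain condition, nice names for reals are
countable. Therefore, such a name is in $M$ iff it is a $\Fn(I,2)$-name, and
the reals of $W$ are the values of the nice names in $M$.

(1) For a nice name $\dot x\in M$, there is in $M$ a maximal antichain of
conditions deciding $\dot x\in\dot R$. Being countable, it is contained in
$\Fn(I,2)$. Thus $\dot x^G\in R$ iff some member of $G\cap\Fn(I,2)$ forces
$\dot x\in\dot R$. This defines $R\cap W$ inside $W$.

(2) Let $\varphi$ be a formula of the given language, and $\dot x\in M$ a nice
name. By the maximal principle, there is a nice name $\dot y$ for which
$\exists y\,\varphi(\dot x,y)\to\varphi(\dot x,\dot y)$ is forced. By
elementarity there is one in $M$. Apply the Tarski--Vaught criterion.
\end{proof}

\section{Towers of Projections}

The results of this section are theorems of $ZFC$. A subset $D$ of a linear
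order $A$ is \emph{cofinal} if each element of $A$ is $\le$ some element of $D$.
\emph{Coinitial} sets are defined dually. Countable sets may be finite or empty.

We start with the countable case of the splitting argument from \cite{TS}.

\begin{lem}[cf.\ {\cite[Lemma 2.7]{TS}}]\label{pieces}
Assume that the linear order $A$ has no countable cofinal subset. Then a
countable union of non-cofinal subsets of $A$ is not cofinal.
\end{lem}

\begin{proof}
Choose a strict upper bound for each of the subsets. The set of these bounds is
countable, so it has a strict upper bound in turn.
\end{proof}

The relation $\sbst^*$ is $F_\sigma$, so a single natural number witnesses that
one set is almost contained in another. For projections, one witness is needed
for each $\e>0$. There are continuum many sequences of witnesses, and Lemma
\ref{pieces} cannot be applied to these. We will instead apply it to one $\e$
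and one open set at a time, and let Baire's theorem assemble the results.

\begin{theorem}\label{category}
Let $X$ be a Polish space, $f:X\to\Proj$ a Borel function, and $A\sbst\cP$ a
chain of any cardinality. Assume that for each $q\in A$, the set
$$X_q=\{x\in X: q\le\pi(f(x))\}$$
is comeager. Then $\bigcap_{q\in A}X_q$ is comeager. The same holds with $\ge$
in place of $\le$.
\end{theorem}

\begin{proof}
The second assertion follows from the first, applied to $1-f$ and
$\{1-q:q\in A\}$. The first is clear if $A$ has a countable cofinal subset, so
assume that it has none. Passing to a dense $G_\delta$ subset of $X$, we may
assume that $f$ is continuous \cite[8.38]{KE}. Fix a countable base of nonempty
open sets for $X$. For a basic set $U$ and $\e>0$, let
$$A(U,\e)=\{q\in A:\|(1-\pi(f(x)))q\|\le\e\text{ for all }x\in U\}.$$
If $q\le q'$ then $q=q'q$, so $\|yq\|\le\|yq'\|$ for all $y\in\C$. Hence
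$A(U,\e)$ is an initial segment of $A$.

Fix $\e>0$ and a nonempty open $O\sbst X$. We claim that
$$A=\bigcup\{A(U,\e):U\sbst O\text{ is basic}\}.$$
Indeed, let $q=\pi(a)\in A$. The sets
$$F_n=\{x\in X:\|(1-f(x))aR_n\|\le\e\}$$
are closed, and their union contains the comeager set $X_q$. By Baire's
theorem, some $F_n$ contains a basic set $U\sbst O$. Then $q\in A(U,\e)$.

By Lemma \ref{pieces}, there is a basic $U\sbst O$ such that $A(U,\e)$ is
cofinal in $A$. As it is an initial segment, it equals $A$. Since $O$ was
arbitrary, the open set
$$O_\e=\bigcup\{U:A(U,\e)=A\}$$
is dense. If $x\in\bigcap_{k\ge 1}O_{1/k}$, then $(1-\pi(f(x)))q=0$ for every
$q\in A$.
\end{proof}

The next corollary is not needed later, but it makes the relation to \cite{TS}
explicit. A countable chain of infinite sets has a pseudo-intersection, so for
diagonal projections it gives back Shelah's theorem.

\begin{cor}
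Let $X$ be a Polish space and $f:X\to\Proj$ continuous. If $A=\pi[f[X]]$ is a
chain, then it has a countable cofinal subset and a countable coinitial subset.
\end{cor}

\begin{proof}
By duality, it is enough to find a countable cofinal subset. Suppose there is
none. As in Shelah's proof, delete from $X$ all basic open sets whose image is
not cofinal in $A$. By Lemma \ref{pieces}, the remaining closed set $Y$ is
nonempty, and every nonempty relatively open subset of $Y$ has a cofinal image.

Let $q=\pi(a)\in A$. For $x\in Y$, the element $(1-q)\pi(f(x))$ is a
projection. Thus $\pi(f(x))\le q$ iff $\|(1-a)f(x)R_n\|\le 1/2$ for some $n$.
The set of these $x$ is therefore $F_\sigma$ in $Y$. Its image is not cofinal,
so it has empty interior and is meager in $Y$. Since $A$ is a chain, Theorem
\ref{category} applies to $Y$ and produces a largest element of $A$, which is
absurd.
\end{proof}

For subsets $A,B$ of an ordered set, $A<B$ means that $a<b$ for all $a\in A$
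and $b\in B$. Say that a linear order with endpoints $0<1$ has the
\emph{$\eta_1$-property} if for all nonempty countable subsets $A<B$, there is
an $x$ with $A<\{x\}<B$.

\begin{lem}[Hadwin \cite{HAD}]\label{eta}
Every maximal chain $L$ in $\cP$ has the $\eta_1$-property.
\end{lem}

We include the short proof.

\begin{proof}
Let $A<B$ be nonempty countable subsets of $L$. Write
$A\cup B=\{q_n:n\in\w\}$, and put $h=\sum_n3^{-n}q_n$. A character of the
commutative unital $C^*$-algebra generated by the $q_n$ is determined by its
value at $h$, so this algebra is generated by $h$ and $1$. By the Weyl--von
Neumann theorem, $h$ has a representative which is diagonal in some orthonormal
basis. Hence $A\cup B$ lies in the corresponding copy of $P(\w)/\Fin$ in $\cP$.
The classical interpolation property of $P(\w)/\Fin$ gives an $r\in\cP$ with
$A<\{r\}<B$.

If no element of $L$ were strictly between $A$ and $B$, then $r$ would be
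comparable with every element of $L$. By maximality it would belong to $L$, a
contradiction.
\end{proof}

\section{Comparing Maximal Chains}

Under $CH$, Lemma \ref{eta} and a back-and-forth argument of length $\w_1$ give
Hadwin's theorem. For larger chains we need to control the cuts which one
element determines in an uncountable set of other elements.

\subsection*{Tight orders}
Let $L$ be a linear order. A set $S\sbst L$ is a \emph{$\sigma$-suborder} of $L$
if for each $x\in L$, the set $\{y\in S:y\le x\}$ has a countable cofinal
subset, and $\{y\in S:y\ge x\}$ has a countable coinitial subset. Countable sets
are $\sigma$-suborders, and so are countable unions of $\sigma$-suborders. Say
that $L$ is \emph{tight} if it has a well-ordering $\prec$ all of whose initial
segments are $\sigma$-suborders of $L$.

These notions come from the study of the weak Freese--Nation property and of
tightly $\sigma$-filtered Boolean algebras (\cite{FKS}, \cite{GE}). The following
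is a variant of the classical uniqueness theorems for $\eta_1$-sets, for which
see \cite{HAR}.

\begin{lem}\label{unique}
Any two tight linear orders with the $\eta_1$-property are isomorphic.
\end{lem}

\begin{proof}
Let $L$ be such an order, and let $\prec$ witness tightness. By recursion on the
length $|s|$ of $s\in 2^{<\w_1}$, we define a convex set $I_s$ and a point
$x_s\in I_s$. Let $I_s$ be the set of points strictly between
$$\{0\}\cup\{x_{s\rs\alpha}:s(\alpha)=1\}
\quad\text{and}\quad
\{1\}\cup\{x_{s\rs\alpha}:s(\alpha)=0\}.$$
For $\alpha<\beta<|s|$, the point $x_{s\rs\beta}$ is above $x_{s\rs\alpha}$ if
$s(\alpha)=1$, and below it otherwise. So the first displayed set is below the
second, and $I_s\neq\emptyset$ by the $\eta_1$-property. Let $x_s$ be the
$\prec$-least element of $I_s$.

If $s$ extends $r\cat 0$ then $x_s<x_r$, and if $s$ extends $r\cat 1$ then
$x_s>x_r$. Apply this to the longest common initial segment $r$ of two distinct
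sequences $s,t$. We see that $x_s\neq x_t$, and that the order between them
depends only on $s$ and $t$, and not on $L$. It remains to prove that
$$L\sm\{0,1\}=\{x_s:s\in 2^{<\w_1}\}.$$

Suppose that $x\in L\sm\{0,1\}$ is missed. Comparing $x$ with the chosen points,
we obtain recursively a branch $b\in 2^{\w_1}$ with $x\in I_{b\rs\alpha}$ for
all $\alpha<\w_1$. Put $y_\alpha=x_{b\rs\alpha}$. The sets $I_{b\rs\alpha}$
decrease and $y_\alpha\notin I_{b\rs(\alpha+1)}$, so
$y_\alpha\prec y_{\alpha+1}$. Therefore, the $\prec$-initial segment
$$S=\{y\in L:y\prec y_\alpha\text{ for some }\alpha<\w_1\}$$
contains every $y_\alpha$. Take a countable $D\sbst S$ containing a cofinal
subset of $\{y\in S:y\le x\}$ and a coinitial subset of $\{y\in S:y\ge x\}$.

If $y\prec y_\alpha$, then $y\notin I_{b\rs\alpha}$. As $D$ is countable, there
is an $\alpha<\w_1$ with $D\cap I_{b\rs\alpha}=\emptyset$. On the other hand,
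$y_\alpha\in S$, so $D$ meets the closed interval with endpoints $y_\alpha$
and $x$. By convexity this interval is contained in $I_{b\rs\alpha}$, a
contradiction.
\end{proof}

\subsection*{Cuts in Cohen extensions}
We return to $V[G]$. Theorem \ref{category} restricts the cuts of an old maximal
chain which a new projection can fill.

\begin{lem}\label{cut}
Let $W=V_I$, where $|I|<\kappa$. Assume that $L$ is a chain in $V[G]$, and that
$S\sbst L$ belongs to $W$ and is a maximal chain there. Then $S$ is a
$\sigma$-suborder of $L$.
\end{lem}

\begin{proof}
Let $p\in L$. We may assume that $p\notin S$, so that $S$ is the union of
$$A=\{q\in S:q<p\}\quad\text{and}\quad B=\{q\in S:q>p\}.$$
By duality, it suffices to show that $A$ has a countable cofinal subset.
Suppose that it does not.

Use (C1) to write $p=\pi(f(c))$, with $c$ Cohen over $W$ and $f:2^\w\to\Proj$ a
Borel function coded in $W$. For $s\in 2^{<\w}$, define in $W$
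$$A_s=\{q\in S:s\Vdash q<\pi(f(\dot c))\}.$$
These are initial segments of $S$, and $A=\bigcup_nA_{c\rs n}$. By Lemma
\ref{pieces}, some $A_{c\rs n}$ is cofinal in $A$, hence equal to $A$. Thus $A$
and $B=S\sm A$ belong to $W$. Consequently, some initial segment $t$ of $c$
forces over $W$ that
$$A<\{\pi(f(\dot c))\}<B.$$

Work in $W$. By (C2), for each $q\in A$ we have $q<\pi(f(x))$ for comeager many
$x\in[t]$, and for each $q\in B$ we have $\pi(f(x))<q$ for comeager many
$x\in[t]$. Apply Theorem \ref{category} in the space $[t]$, once to $A$ and once
to $B$. We get an $x\in[t]$ such that $r=\pi(f(x))$ is an upper bound of $A$ and
a lower bound of $B$. If $B$ has a least element, we intersect with one more
comeager set to make $r$ different from it.

Since $S$ is maximal in $W$, we have $r\in S$. If $r\in B$, then it is the least
element of $B$, which we have excluded. So $r$ is the largest element of $A$,
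and $\{r\}$ is cofinal in $A$, contrary to our assumption.
\end{proof}

\subsection*{Hadwin's conjecture}
To obtain a tight well-ordering, we arrange the intermediate models along a
\emph{high Davies-tree}.

\begin{lem}[D.~Soukup, L.~Soukup {\cite[\S8]{SO}}]\label{davies}
Assume {\rm(1)} or {\rm(2)} of Theorem \ref{chains}, and let $z$ be a set. For a
sufficiently large regular $\theta$, there are countably closed
$M_\alpha\prec H(\theta)$, $\alpha<\kappa$, such that:
\begin{enumerate}
\item $|M_\alpha|=\aleph_1$ and $z\in M_\alpha$ for all $\alpha$,
\item $[\kappa]^\w\sbst\bigcup_{\alpha<\kappa}M_\alpha$, and
\item for $0<\beta<\kappa$, there are countably closed
$N_{\beta,j}\prec H(\theta)$, $j<\w$, each having $z$ as an element, with
$\bigcup_{\alpha<\beta}M_\alpha=\bigcup_{j<\w}N_{\beta,j}$.
\end{enumerate}
\end{lem}

The case $\kappa=\aleph_2$, which is enough for Problem \ref{hadwin}, is
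elementary. Under $CH$ we have $\aleph_2^{\aleph_0}=\aleph_2$, so there is an
increasing sequence of models satisfying (1) and (2). If $\beta$ is a successor
or has cofinality $\w_1$, then $\bigcup_{\alpha<\beta}M_\alpha$ is itself a
countably closed elementary submodel. Otherwise, it is the union of countably
many of the $M_\alpha$.

\begin{proof}[Proof of Theorem \ref{chains}]
In both cases $\kappa^{\aleph_0}=\kappa$ in $V$, so $\fc=\kappa$ in $V[G]$. Let
$L$ be a maximal chain in $V[G]$. By Lemmas \ref{eta} and \ref{unique}, it
suffices to show that $L$ is tight.

Let $\dot R$ be a name for $R=\{a\in\Proj:\pi(a)\in L\}$. For $M$ suitable for
$\dot R$, let $L_M$ be the set of elements of $L$ with a representative in
$V_{M\cap\kappa}$. The statement that $R$ represents a maximal chain involves
only quantification over reals. By Lemma \ref{reflect}, $L_M$ belongs to
$V_{M\cap\kappa}$ and is a maximal chain there. By Lemma \ref{cut}, $L_M$ is a
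$\sigma$-suborder of $L$.

Every real depends on countably many coordinates, and $M$ is countably closed.
Hence, for $p\in L$,
\begin{equation}\label{support}
p\in L_M\iff p\in\C^{V_J}\text{ for some }J\in M\cap[\kappa]^\w.
\end{equation}
In $V$, apply Lemma \ref{davies} to $z=(\kappa,\dot R)$. All of the models
$M_\alpha$ and $N_{\beta,j}$ are suitable, since
$|N_{\beta,j}|\le|\beta|\cdot\aleph_1<\kappa$. By \eqref{support},
$L=\bigcup_{\alpha<\kappa}L_{M_\alpha}$, and for $0<\beta<\kappa$,
$$L_{<\beta}:=\bigcup_{\alpha<\beta}L_{M_\alpha}
=\bigcup_{j<\w}L_{N_{\beta,j}}.$$
So $L_{<\beta}$ is a $\sigma$-suborder of $L$, as is $L_{<0}=\emptyset$. Also,
$|L_{M_\beta}|\le\aleph_1$, because $M_\beta$ contains only $\aleph_1$ names.

Well-order each set $L_{M_\beta}\sm L_{<\beta}$ in type at most $\w_1$, and
concatenate these well-orderings in the order of their indices $\beta$. A proper
initial segment of the resulting well-ordering is the union of some $L_{<\beta}$
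and a countable set, and is thus a $\sigma$-suborder. Trivially $L$ is one as
well. Hence $L$ is tight.
\end{proof}

Together with Wofsey's result, this gives the following.

\begin{cor}
If $ZFC$ is consistent, then the assertion that all maximal chains in $\cP$ are
order-isomorphic is independent of $ZFC+\lnot CH$.
\end{cor}

\begin{rem}\
\begin{enumerate}
\item The proof of Lemma \ref{unique} identifies the common order type. It is
that of the surreal numbers of countable length, with two endpoints added.
\item All of the arguments remain valid if only diagonal projections are
considered. Thus, in the same models, the maximal chains in $P(\w)/\Fin$ have
this order type too.
\end{enumerate}
\end{rem}

\section{Automorphisms}

In Lemma \ref{cut}, a new projection determined a set of old elements, and
Baire category let us analyze this set in the old model. We now consider the
old elements which commute with a new operator. Reflecting an automorphism to
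an intermediate model, and extracting a Borel definition from a Cohen name, are
ideas that go back to Shelah's work on $P(\w)/\Fin$ \cite[Chapter IV]{SH}. What
is special about $\C$ is that it suffices to define the image of one subalgebra.

The \emph{graph} of an automorphism $\Phi$ of $\C$ is the set
$$\Gamma_\Phi=\{(a,b)\in\B_1\times\B_1:\Phi(\pi(a))=\pi(b)\}.$$
The following consequence of Theorem \ref{farah} is well known.

\begin{lem}\label{analytic}
If $\Gamma_\Phi$ is analytic, then $\Phi$ is inner.
\end{lem}

\begin{proof}
Fix a $\mathbf{\Sigma}^1_1$ definition of $\Gamma=\Gamma_\Phi$. Consider the
following statements.
\begin{enumerate}
\item Both coordinate projections of $\Gamma$ are equal to $\B_1$.
\item If $(a_i,b_i)\in\Gamma$ for $i<3$, and $P$ is a noncommutative complex
$*$-polynomial, then $P(a_0,a_1,a_2)\in\K$ iff $P(b_0,b_1,b_2)\in\K$.
\end{enumerate}
Both are true and $\mathbf{\Pi}^1_2$. Every model of $ZFC$ has a forcing
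extension satisfying $OCA$ (see the introduction to \cite{FA}). By Shoenfield's
absoluteness theorem, (1) and (2) hold in such an extension. They imply that
$\Gamma$ induces there a bijection of the unit ball of $\C$, which extends by
homogeneity to an automorphism. By Theorem \ref{farah}, the extension satisfies:
\begin{quote}
There is a $u\in\B_1$ such that $\pi(u)$ is unitary, and $uau^*-b\in\K$ for all
$(a,b)\in\Gamma$.
\end{quote}
This statement is $\mathbf{\Sigma}^1_2$, so it holds in the original model.
\end{proof}

Fix a unitary identification of $H\otimes H$ with $H$, given by a recursive
bijection between $\w\times\w$ and $\w$. Then $a\otimes b\in\B$ for $a,b\in\B$.
Let
$$\cM=\{\pi(a\otimes 1):a\in\B\},$$
and for an automorphism $\Phi$, let
$$N_\Phi=\{b\in\B_1:\pi(b)\in\Phi[\cM]\}.$$
An element of $\cM$ is determined by countably many algebraic relations in
$\C$. This is the reason for the next theorem.

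\begin{theorem}\label{range}
If $N_\Phi$ is analytic, then $\Phi$ is inner.
\end{theorem}

\begin{proof}
Let $e_{ij}\in\B$ be the matrix units, so that $e_{ii}ae_{jj}=a_{ij}e_{ij}$ for
an operator $a$ with matrix $(a_{ij})$. Choose $w_{ij}\in\B_1$ with
$\pi(w_{ij})=\Phi(\pi(e_{ij}\otimes 1))$. As $e_{ij}\otimes 1$ is not compact,
neither is $w_{ij}$. We claim that for $a,b\in\B_1$, the equality
\begin{equation}\label{amplified}
\Phi(\pi(a\otimes 1))=\pi(b)
\end{equation}
holds iff
\begin{equation}\label{entries}
b\in N_\Phi,\text{ and }w_{ii}bw_{jj}-a_{ij}w_{ij}\in\K\text{ for all }i,j.
\end{equation}
Clearly \eqref{amplified} implies \eqref{entries}. Conversely, assume
\eqref{entries}, and take $a'\in\B$ with $\pi(b)=\Phi(\pi(a'\otimes 1))$. Then
$w_{ii}bw_{jj}-a'_{ij}w_{ij}\in\K$ as well. So $(a_{ij}-a'_{ij})w_{ij}\in\K$ for
all $i,j$, and $a=a'$.

It follows that \eqref{amplified} is an analytic relation. Let $v$ be the
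isometry $\xi\mapsto\xi\otimes e_0$, and choose $w\in\B_1$ with
$\pi(w)=\Phi(\pi(v))$. Since $a=v^*(a\otimes 1)v$, we have
$$\Phi(\pi(a))=\pi(w)^*\,\Phi(\pi(a\otimes 1))\,\pi(w).$$
Thus, for $a,d\in\B_1$, we have $(a,d)\in\Gamma_\Phi$ iff some $b\in\B_1$
satisfies \eqref{amplified} and $d-w^*bw\in\K$. Hence $\Gamma_\Phi$ is analytic,
and Lemma \ref{analytic} applies.
\end{proof}

Next we show that a single generic unitary detects membership in $\cM$. We use
the following classical result.

\begin{theorem}[Johnson, Parrott \cite{JP}]\label{JP}
Let $\mathcal{N}\sbst\B$ be a von Neumann algebra of type $\mathrm{I}$, with
commutant $\mathcal{N}'$. If $a\in\B$ and $ay-ya\in\K$ for all
$y\in\mathcal{N}$, then $a\in\mathcal{N}'+\K$.
\end{theorem}

\begin{lem}\label{meager}
If $a\in\B$ and $\pi(a)\notin\cM$, then
$$Z_a=\{u\in\cU:\pi(a)\text{ commutes with }\pi(1\otimes u)\}$$
is a meager Borel subset of $\cU$.
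\end{lem}

\begin{proof}
$Z_a$ is a Borel subgroup of the Polish group $\cU$. Suppose that it is not
meager. By Pettis' theorem \cite[9.9]{KE} it is open, and since $\cU$ is
connected, $Z_a=\cU$. The unitaries span $\B$, so $a$ commutes modulo $\K$ with
the type I factor $1\otimes\B$. The commutant of this factor is $\B\otimes 1$.
By Theorem \ref{JP}, $\pi(a)\in\cM$.
\end{proof}

\begin{theorem}\label{extend}
Let $W=V_I$, where $|I|<\kappa$, and let $\Psi\in W$ be an automorphism of
$\C^W$. If $\Psi$ extends to an automorphism $\Phi$ of $\C$ in $V[G]$, then
$\Psi$ is inner in $W$.
\end{theorem}

\begin{proof}
The Polish space $\cU$ has no isolated points, so a dense $G_\delta$ subset of
it is homeomorphic to a dense $G_\delta$ subset of $2^\w$. Since $V[G]$ contains
a Cohen real over $W$, it contains a unitary $u$ which avoids every meager Borel
subset of $\cU$ coded in $W$. Elements of $\cM^W$ commute with
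$\pi(1\otimes u)$. By Lemma \ref{meager}, applied in $W$, no other element of
$\C^W$ does. That is,
$$\cM^W=\{y\in\C^W:y\text{ commutes with }\pi(1\otimes u)\}.$$

Choose $z\in\B_1$ with $\pi(z)=\Phi(\pi(1\otimes u))$, and let $N$ be the set
$N_\Psi$ as computed in $W$. Apply $\Phi$ to the last equality. Since $\Phi$
extends $\Psi$, which maps $\C^W$ onto itself, we get
\begin{equation}\label{commutant}
N=\{b\in\B_1^W:bz-zb\in\K\}.
\end{equation}
By (C1), $z=f(c)$ for a Cohen real $c$ over $W$ and a Borel function
$f:2^\w\to\B_1$ coded in $W$. Now $N\in W$, and \eqref{commutant} holds in
$W[c]$. So some initial segment $s$ of $c$ forces \eqref{commutant} over $W$,
with $f(\dot c)$ in place of $z$.

Work in $W$, and consider the Borel set
$$E=\{(b,x)\in\B_1\times[s]:bf(x)-f(x)b\in\K\}.$$
By (C2), the section $E_b$ is comeager in $[s]$ if $b\in N$, and is meager
otherwise. By the Montgomery--Novikov theorem \cite[16.1]{KE}, the set of points
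at which a Borel set has a comeager section is Borel. Thus $N$ is Borel, and
$\Psi$ is inner by Theorem \ref{range}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inner}]
Let $\Phi$ be an automorphism of $\C$ in $V[G]$. Take $M$ suitable for a name of
$\Gamma_\Phi$, and let $W=V_{M\cap\kappa}$. Being the graph of an automorphism,
and being the graph of an inner automorphism, are both expressible by
quantifying over reals. By Lemma \ref{reflect}, $\Gamma_\Phi\cap W$ belongs to
$W$, and is there the graph of an automorphism $\Psi$. Clearly $\Phi$ extends
$\Psi$. By Theorem \ref{extend}, $\Psi$ is inner in $W$. By Lemma
\ref{reflect}(2), $\Phi$ is inner in $V[G]$.
\end{proof}

Theorem \ref{inner} makes no assumption on the ground model, and we can take
advantage of that.

\begin{cor}\label{consistent}
Each of the following is relatively consistent with all automorphisms of $\C$
being inner.
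\begin{enumerate}
\item $P(\w)/\Fin$ has a nontrivial automorphism.
\item $\fc$ is arbitrarily large, and either regular or singular.
\item $\fb=\aleph_1$ and $2^{\aleph_0}<2^{\aleph_1}$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Add $\aleph_2$ Cohen reals to a model of $CH$. By Shelah and Stepr\=ans
\cite{SS}, $P(\w)/\Fin$ has nontrivial automorphisms in the extension.

(2) Use the models of Theorem \ref{chains}(2).

(3) Add $\aleph_2$ Cohen reals to a model of $CH$ in which
$2^{\aleph_1}=\aleph_3$.
\end{proof}

Our two theorems can also be combined.

\begin{cor}
In the models of Theorem \ref{chains}, the maximal chains in $\cP$ have a single
order type, but form $2^\fc$ orbits under the automorphism group of $\C$.
\end{cor}

\begin{proof}
By Theorem \ref{inner} there are only $\fc$ automorphisms, so it is enough to
find $2^\fc$ maximal chains. Enumerate one maximal chain as in the proof of
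Lemma \ref{unique}. For $s\in 2^\w$, the projections $x_s$ and
$x'_s=x_{s\cat 0}+x_{s\cat 1}-x_s$ are incomparable, and both lie in the
interval $[x_{s\cat 0},x_{s\cat 1}]$ of $\cP$. Of any two such intervals, one is
below the other. For each $D\sbst 2^\w$, extend the chain
$\{x_s:s\in D\}\cup\{x'_s:s\in 2^\w\sm D\}$ to a maximal one. Different sets $D$
give different maximal chains.
\end{proof}

High Davies-trees need not exist for every $\kappa$ of uncountable cofinality,
even under $GCH$ \cite{SO}. So our proof leaves the following open.

\begin{Qn}
Are all maximal chains in $\cP$ order-isomorphic after adding an arbitrary
number of Cohen reals to an arbitrary model of $CH$?
\end{Qn}

\begin{rem}\
\begin{enumerate}
\item In Theorem \ref{inner}, one cannot allow $\kappa=\fc$. Adding $\aleph_1$
Cohen reals preserves $CH$, which yields outer automorphisms.
\item Nor can one use random reals instead of Cohen reals. Adding $\aleph_2$
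random reals to a model of $CH$ with $2^{\aleph_1}=\aleph_3$ gives
$\fd=\aleph_1$ and $2^{\aleph_0}<2^{\aleph_1}$, and the Farah--Geschke result
applies.
\item By Corollary \ref{consistent}(3), the hypothesis $\fd=\aleph_1$ in that
result cannot be omitted, or even weakened to $\fb=\aleph_1$.
\end{enumerate}
\end{rem}

\end{document}
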